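\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Convexity of the effective action and zero charge\\in four-dimensional Abelian Higgs models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the renormalised charge of the four-dimensional Abelian Higgs model vanishes, as predicted by Landau. Namely, if a continuum limit satisfies axioms of Osterwalder--Schrader type and contains a charged field, then its gauge field is identically zero. The bare charge and the bare potential are arbitrary, may depend on the lattice spacing in any way, and need not stay bounded. The result also covers the frozen Villain model, which is dual to compact $U(1)$ lattice gauge theory.

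The proof rests on a correlation inequality, by which the non-Gaussian part of the effective action is convex, and on an estimate for sources spread over many small scales.
\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph*{Coupling scalar and gauge fields in dimension four}
Integrating out a free scalar field coupled to a connection multiplies the law of the connection by an inverse determinant. In dimensions two and three, Perruchaud and Sauzedde \cite{PS} wrote this determinant as an expectation over a Brownian loop soup. They suggested that such a weight raises the inverse temperature of a Yang--Mills field. They also predicted that in dimension four their product over loops diverges as a power of the cut-off, with an exponent governed by the Yang--Mills energy.

For the group $U(1)$, these two predictions combine into the one-loop formula
\begin{equation}\label{eq:landau}
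g_R^{-2}\approx g^{-2}+c\log(1/\varepsilon),\qquad c>0.
\end{equation}
Here $g$ is the bare charge, $g_R$ the charge at unit distance, and $\varepsilon$ the lattice spacing. Landau and Pomeranchuk \cite{LP} concluded from the analogous formula for electrons that $g_R$ tends to zero however large $g$ may be. The formula is perturbative, so it does not rule out a non-trivial limit at some finite or infinite bare coupling.

In lower dimension the coupled field exists. See \cite{BFS,BCCKM} for the Abelian model in dimension two, \cite{Balaban,King} for dimension three, and \cite{BCHZ} for the recent non-Abelian construction in dimension two. Our subject is dimension four.

\paragraph*{Vanishing of the charge}
Consider a complex scalar field $\phi$ on $\Z^4$, with an arbitrary rotation-invariant potential, coupled to a non-compact gauge field of curvature $F$. Let $\varepsilon\to0$, with all parameters depending on $\varepsilon$, and suppose that the renormalised Green functions converge. We assume that the limit is Euclidean invariant and clustering, and that its singularities at coinciding points are at most polynomial. Theorem~\ref{th:main} states that
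\[
\text{\emph{either the two-point function of $\phi$ vanishes in the limit, or $F$ does.}}
\]
No coupling is assumed to be small. Nothing is assumed about the phase, the order of the transition, or the existence of a scale-invariant limit at short distances.

The theorem excludes limits that satisfy these axioms. We do not prove that every subsequential limit satisfies them, and we obtain no rate in \eqref{eq:landau}. Nor do we prove that the decoupled scalar field is Gaussian.

For the one-component scalar field without gauge interaction, triviality is due to Aizenman \cite{Aiz} and Fr\"ohlich \cite{Fro} above dimension four, and to Aizenman and Duminil-Copin \cite{ADC} in dimension four. These proofs use the repulsion between the paths of a random walk or random current representation. They do not apply here, because opposite charges attract.

On the side of gauge theory, the closest ideas are old. K\"all\'en \cite{Kallen} argued that the renormalisation constants of electrodynamics cannot all be finite. By the theorem of Jost, Schroer, Federbush and Johnson \cite{FJ,Pohl}, a field with a free two-point function is free; this excludes charged theories that are exactly scale invariant. A related structural obstruction is studied in \cite{BCM}. The difficulty left by these arguments is a theory in which $F$ becomes free only asymptotically, while charged loops are rare at small scales without being absent.

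\paragraph*{Convexity of the effective action}
Let $Q(\sigma)$ be the variance of $F(\sigma)$. Our first tool is that
\[
\Psi(\sigma)=\log\E\big[e^{iF(\sigma)}\big]+\tfrac12Q(\sigma)
\]
is convex, and remains so when charged fields are inserted in the expectation. For lattice Gaussian measures, this is an inequality of Regev and Stephens-Davidowitz \cite{RSD}. We obtain it for every potential by combining their Cauchy--Schwarz argument with Ginibre's duplication \cite{Ginibre}.

A charge at the origin sends a unit of flux through every sphere around it. By convexity, a source of amplitude $\lambda$ can exploit this flux to increase $\Psi$ by an amount of order $\lambda$ at each scale. Reflection positivity removes the charge at a price which is bounded at each scale. Hence, if $F\neq0$, then $\Psi$ grows in proportion to the number of scales that the source covers.

\paragraph*{Sources at small scales}
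The technical estimate, Proposition~\ref{prop:tech}, says that such growth is impossible when the bare charge is bounded. The covariance of $F$ then becomes that of a free field at short distances. This is a statement about the vacuum, whereas a source covering many scales probes states that are very unlikely in the vacuum. We bridge the gap with a uniform form of the Reeh--Schlieder theorem: a local operator which is small on the vacuum is small on all states of bounded energy. Its proof is in the spirit of the work of Buchholz and Wanzenberg \cite{Buchholz,BW} on finite-energy states at spacelike infinity.

\paragraph*{Outline}
Section~\ref{sec:frame} introduces the models and ends with the main theorem. Section~\ref{sec:ineq} proves three lattice inequalities, and Section~\ref{sec:large} rules out large bare charges. Section~\ref{sec:proof} proves the theorem conditionally on Proposition~\ref{prop:tech}, which is established in Section~\ref{sec:tech}. Appendix~\ref{app} contains the two facts about local operators used there.

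\section{General framework}\label{sec:frame}

\subsection{Lattice fields and their Green functions}

Both on the lattice and on $\R^4$, we write $\delta$ for the adjoint of $\dd$, and $\Delta=\dd\delta+\delta\dd$. The scalar product and norm of $\ell^2$ or $L^2$ are $\la\cdot,\cdot\ra$ and $\|\cdot\|$.

On the torus $(\Z/2L\Z)^4$, consider a real $1$-form $A$ and a complex function $\phi=\rho e^{i\vartheta}$, with law proportional to
\begin{equation}\label{eq:measure}
\exp\Big(-\frac{\|\dd A\|^2}{2g^2}-\frac{\mu^2\|A\|^2}2\Big)\prod_{\ell}v_\ell(u_\ell)\,\dd A\prod_x\nu(\dd\phi_x),\qquad u=A+\dd\vartheta.
\end{equation}
Here $g>0$ is the bare charge and $\mu>0$ is an infrared regulator. We allow two families of weights on the edges $\ell=xy$.
\begin{itemize}
\item \emph{Scalar electrodynamics.} We take $v_\ell(u)=\exp(\rho_x\rho_y\cos u)$. The measure $\nu$ is any non-zero rotation-invariant measure on $\mathbb C$ with $\int e^{c|\phi|^2}\dd\nu<\infty$ for some $c>4$. This includes quartic potentials with a bare mass term of either sign, fields of fixed length, and the massive free field.
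\item \emph{The Villain model.} We take $\rho\equiv1$, $\vartheta$ uniform, and $v_\ell(u)=\sum_{n\in\Z}e^{-\varkappa(u+2\pi n)^2/2}$.
\end{itemize}
In both cases the Fourier coefficients of $v_\ell$ are even and satisfy $0\le\hat v_\ell(n)\le\hat v_\ell(0)$. The measure is reflection positive in the coordinate hyperplanes through sites. By the chessboard estimate, the moments of $\phi_x$ are bounded uniformly in $L$ and $\mu$.

A \emph{dressing} of distinct points $x_1,y_1,\dots,x_n,y_n$, $n\ge0$, is a real $1$-form $h=\gamma+\delta\tau$ on $\Z^4$, where $\gamma$ is finitely supported, $\tau\in\ell^2$, and $\delta h=\sum_i(\mathbf 1_{x_i}-\mathbf 1_{y_i})$. To it corresponds the gauge-invariant correlation
\[
\Gamma(h)=\E\Big[\prod_{i\le n}\phi_{x_i}\bar\phi_{y_i}\;e^{i\la A,h\ra}\Big].
\]
A \emph{state} is any limit of these functions, for finitely supported $h$, along a sequence with $L\to\infty$ and $\mu\to0$. In the Villain model we also allow $\varkappa\to\infty$ along the sequence. By Lemma~\ref{le:dom} below, $\Gamma$ extends to all dressings by continuity in $\tau$.

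The Coulomb field $h_{x,y}=\dd\Delta^{-1}\sum_i(\mathbf 1_{x_i}-\mathbf 1_{y_i})$ is a dressing. For a $2$-form $\sigma\in\ell^2$, set
\[
S_n(x,y;\sigma)=\Gamma(h_{x,y}+\delta\sigma).
\]
These are the Green functions of $\phi$ in the Landau gauge, as in \cite{KK}, with a source $\sigma$ for the curvature. In particular $S_0$ is the characteristic functional of $\dd A$.

\subsection{Continuum limits}

Let $\varepsilon_k\to0$. We identify a lattice $2$-form $\sigma$ with the form on $\R^4$ whose coefficients equal $\varepsilon_k^{-2}\sigma$ on the cubes of $\varepsilon_k\Z^4$. This is an isometry from $\ell^2$ into $L^2$.

\begin{definition}
Take any sequence of states, with bare charges $g_k$ and Green functions $S_n^{(k)}$, and any constants $Z_k>0$. A triple $(S_0,S_1,S_2)$ of finite functions is their \emph{continuum limit} if, for $n\le2$,
\[
Z_k^{-n}S_n^{(k)}(x^k,y^k;\sigma_k)\longrightarrow S_n(x,y;\sigma)
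\]
whenever $\varepsilon_k(x^k,y^k)$ tends to a family $(x,y)$ of distinct points and $\sigma_k\to\sigma$ in $L^2$.
\end{definition}

Such a limit is automatically continuous in $\sigma$.

\begin{definition}
A continuum limit is \emph{regular} if it has the following properties.
\begin{itemize}
\item[(E)] The $S_n$ are invariant under Euclidean motions.
\item[(C)] $S_0(\sigma+\tau(\cdot-z))\to S_0(\sigma)S_0(\tau)$ as $|z|\to\infty$, for all $\sigma,\tau\in L^2$.
\item[(T)] For points in any fixed bounded set, there is a constant $C$ such that
\[
S_n(x,y;\sigma)\le C(1+D^{-1})^C\exp(C\|\sigma\|^2),\qquad n=1,2,
\]
where $D$ is the smallest distance between two of the points.
\end{itemize}
\end{definition}

These are the invariance, clustering and regularity axioms of Euclidean field theory \cite{OS,GJ}, for at most two pairs of charges. Reflection positivity will be inherited from the lattice.

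\subsection{Vanishing of the renormalised charge}

\begin{theorem}\label{th:main}
Let $(S_0,S_1,S_2)$ be a regular continuum limit, and suppose that $S_1$ is not identically zero. Then $S_0\equiv1$, and $S_1(x,y;\sigma)$ does not depend on $\sigma$.
\end{theorem}

Write $\Pi$ for the orthogonal projection of $L^2$ onto the closure of the exact $2$-forms. The field $A$ is normalised so that $\phi$ has unit charge, and a Maxwell field of charge $g_R$ then has $S_0(\sigma)=\exp(-g_R^2\|\Pi\sigma\|^2/2)$. The conclusion $S_0\equiv1$ therefore says that the renormalised charge is zero at every scale.

\begin{remark}
Both alternatives occur. A very heavy scalar field leaves a Maxwell field and $S_1\equiv0$. A free massive scalar field, with $g_k\to0$ fast enough, gives $S_1>0$ and $S_0\equiv1$. Some bound such as (T) is needed in our argument. In Stueckelberg's theory of a massive photon, $g_R>0$ and the analogues of the inequalities of Section~\ref{sec:ineq} hold, but the charged two-point function grows like $\exp(c|x-y|^{-2})$.
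\end{remark}

\begin{remark}
The Villain model with $\varkappa=\infty$ and $g^2=4\pi^2\beta$ is dual to compact $U(1)$ lattice gauge theory with Villain action at inverse coupling $\beta$ \cite{FS}. Under this duality $\phi$ becomes the monopole field of \cite{FM}. The theorem thus excludes every regular continuum limit of compact electrodynamics with monopoles of non-zero renormalised magnetic charge. A non-Gaussian continuum limit at the deconfinement transition was proposed on numerical grounds in \cite{JLN}.
\end{remark}

\section{Three inequalities on the lattice}\label{sec:ineq}

It suffices to prove each inequality on the torus, for finitely supported forms. The first one is classical \cite{BFS}.

\begin{lemma}\label{le:dom}
We have $\E[e^{\la\dd A,\sigma\ra}]\le\exp(g^2\|\sigma\|^2/2)$.
\end{lemma}

\begin{proof}
Expand the weights in Fourier series and integrate $\phi$. This gives $\sum_Jc_Je^{i\la A,J\ra}$ with $c_J\ge0$, a sum over integer currents. It multiplies the Gaussian measure of covariance $\mathsf C=(g^{-2}\delta\dd+\mu^2)^{-1}$. Integrating against $e^{\la A,h\ra}$ gives
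\[
e^{\la h,\mathsf Ch\ra/2}\sum_Jc_J\,e^{-\la J,\mathsf CJ\ra/2}e^{i\la J,\mathsf Ch\ra}.
\]
The sum is largest in modulus at $h=0$, and $\la\delta\sigma,\mathsf C\delta\sigma\ra\le g^2\|\sigma\|^2$.
\end{proof}

The second inequality is the source of convexity.

\begin{lemma}\label{le:par}
For every dressing $h$ and every $\sigma\in\ell^2$, we have $\Gamma(h)\ge0$ and
\begin{equation}\label{eq:par}
\Gamma(h+\delta\sigma)\,\Gamma(h-\delta\sigma)\ge\Gamma(h)^2\,\Gamma(\delta\sigma)^2.
\end{equation}
\end{lemma}

\begin{proof}
Positivity follows from the same Fourier expansion. For \eqref{eq:par}, view $\Theta=(\vartheta,A)$ as an element of the Abelian group $(\R/2\pi\Z)^{\mathrm{sites}}\times\R^{\mathrm{edges}}$. The observable in $\Gamma(h)$ is $R(\rho)\chi(\Theta)$, with $R$ a monomial and $\chi$ a character. The function $\psi=e^{i\la\dd A,\sigma\ra}$ is also a character.

Take two independent copies, and write $\Theta=p-q$ and $\Theta'=p+q$. This substitution sends Haar measure to a multiple of Haar measure. Let $K(p,q)$ be the joint density multiplied by $R(\rho)$ and integrated over $\rho$ and $\rho'$. We claim that $K$ is a positive semi-definite kernel.

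The Gaussian factor has the form $f(p)f(q)$. Write $p_\ell$ for the value of $u_\ell$ at $p$. In scalar electrodynamics, set $J=\rho_x\rho_y$ and $J'=\rho'_x\rho'_y$. The edge $\ell=xy$ contributes
\[
\exp\big((J+J')\cos p_\ell\cos q_\ell+(J-J')\sin p_\ell\sin q_\ell\big).
\]
Expand these exponentials. The functions $R(\rho)$ and $J\pm J'$ are polynomials with non-negative coefficients in the variables $\rho_x\pm\rho_x'$. Every monomial in these variables has a non-negative integral, by the symmetry $\rho_x\leftrightarrow\rho'_x$. So $K$ is a sum of terms $f(p)f(q)$, with $f$ real and with non-negative coefficients. In the Villain model the same holds because
\[
v(p-q)v(p+q)=\sum_{j=0,1}f_j(p)f_j(q),\qquad f_j(p)=\sum_ne^{-\varkappa(p+\pi j+2\pi n)^2}.
\]

The form $\mathcal K(\chi_1,\chi_2)=\iint K(p,q)\chi_1(p)\overline{\chi_2(q)}$ therefore satisfies the Cauchy--Schwarz inequality. Returning to $\Theta$ and $\Theta'$, we find, up to a common normalisation,
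\[
\mathcal K(\chi_1,\chi_1)=\E[R\chi_1],\qquad\mathcal K(\chi\psi,\chi\bar\psi)=\E[R\chi]\,\E[\psi].
\]
Applying the inequality to $\chi\psi$ and $\chi\bar\psi$ gives \eqref{eq:par}.
\end{proof}

Let $\theta$ be the reflection in a coordinate hyperplane through sites, and set $h^\theta=-\theta^*h$. The \emph{fold} $h_\pm$ equals $h$ on the $\pm$ side, $h^\theta$ on the other side, and $0$ on the edges contained in the hyperplane. Folding is defined in the same way for $2$-forms, and it commutes with $\delta$ on them. Note that $h_++h_-=h+h^\theta$.

\begin{lemma}\label{le:fold}
If no charge of the dressing $h$ lies on the hyperplane, then $h_\pm$ are dressings and
\[
\Gamma(h)^2\le\Gamma(h_+)\Gamma(h_-).
\]
\end{lemma}

\begin{proof}
Write the observable as $O_+O_-$, where $O_\pm$ depends on the closed $\pm$ half-space and the edges of the hyperplane are shared equally. Then $O_\pm\cdot\overline{O_\pm\circ\theta}$ is the observable of $h_\pm$. The claim is the Cauchy--Schwarz inequality of reflection positivity.
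\end{proof}

\begin{remark}\label{rk:conv}
This inequality passes to continuum limits. A fold of $h_{x,y}$ differs from the Coulomb field of its own charges by a co-closed form $f$. On each side, $f$ is the Coulomb field of a neutral family of charges lying on the other side. By the asymptotics of the lattice Green function, after rescaling $f$ converges off the hyperplane and is bounded by $C(1+|z|)^{-4}$. It thus converges in $L^{4/3}$. By the Sobolev inequality, $f=\delta\tau$ where $\tau=\dd\Delta^{-1}f$ converges in $L^2$.
\end{remark}

\section{Large bare charges}\label{sec:large}

In this section we show that a large bare charge makes charged fields heavy, whatever the potential. None of (E), (C), (T) is used.

\begin{lemma}\label{le:decay}
There is an absolute constant $g_*$ with the following property. Consider a state with $g\ge g_*$, and a dressing $h$ of two points $x,y$ such that $|h_\ell|<1/4$ on all but $K$ edges. Then
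\[
\Gamma(h)\le C\exp(-|x-y|_1),
\]
where $C$ depends only on $K$ and on the state.
\end{lemma}

\begin{proof}
By approximation, we may work on the torus with $h$ finitely supported and $\mu\le1/g$. Since $\delta\dd\le16$, we have $\mathsf C\ge g^2/17=:2c$. Under the Gaussian measure, $A$ is thus the sum of a Gaussian form $A'$ and of independent centred variables of variance $2c$ on the edges.

Integrate out the latter, and set $u'=A'+\dd\vartheta$. Up to a phase that does not depend on $\vartheta$, the edge $\ell$ contributes $V(h_\ell)$, where
\[
V(t)=\sum_n\hat v_\ell(n)\,e^{-c(n+t)^2+inu'_\ell}.
\]
The weight in the partition function is $V(0)$, and $|V(t)|\le V(0)$ for all $t$. Write $V(t)=\hat v_\ell(0)e^{-ct^2}(1+R(t))$. Pairing $n$ with $-n$ shows that, for $|t|\le1/4$,
\[
|R(t)|\le\eta,\qquad|\Re R(t)-R(0)|\le\eta t^2,\qquad|\Im R(t)|\le\eta|t|,
\]
where $\eta>0$ depends only on $c$ and tends to $0$ as $c\to\infty$. Split $V=V^{\mathrm{closed}}+V^{\mathrm{open}}$ according to
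\[
1+R=(1-2\eta)+(2\eta+R).
\]
Since $2\eta+\Re R\ge\eta$, we have $|2\eta+R(t)|\le2\eta+R(0)+2\eta t^2$. For large $c$, it follows that
\[
|V^{\mathrm{closed}}|+|V^{\mathrm{open}}|\le V(0),\qquad|V^{\mathrm{open}}|\le6\eta V(0).
\]
On the $K$ exceptional edges, we declare all of $V$ open.

Now expand the product over the edges. Closed edges do not depend on $\vartheta$. If no open path joins $x$ to $y$, rotating the phases in the cluster of $x$ shows that the term vanishes. Summing over self-avoiding paths, we get
\[
\Gamma(h)\le\E|\phi_x\phi_y|\sum_{j\ge|x-y|_1}8^j(6\eta)^{j-K}.
\]
It remains to choose $g_*$ so that $48\eta\le e^{-1}$.
\end{proof}

The constants $Z_k$ are arbitrary, so we must turn this bound into one on ratios.

\begin{prop}\label{prop:large}
If $g_k\ge g_*$ for infinitely many $k$, then every continuum limit has $S_1\equiv0$.
\end{prop}

\begin{proof}
We pass to this subsequence. By continuity, it suffices to treat a smooth compactly supported $\sigma$. Let $h=h_{x^k,y^k}+\delta\sigma_k$, with $\sigma_k$ the natural discretisation. Choose two parallel coordinate hyperplanes $\mathcal P$ and $\mathcal P'$ strictly between the points $x$ and $y$, with $\mathcal P$ on the side of $x$. Their lattice distance $T$ is of order $1/\varepsilon_k$. For large $k$, we have $|h_\ell|<1/4$ in the slab between them.

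Let $h^{(m)}$ consist of the part of $h$ before $\mathcal P$, then $2m$ successive mirror copies of the slab, and finally the mirror image of the first part. Set $\Gamma_m=\Gamma(h^{(m)})$. Folding one slab away from the middle gives $\Gamma_m^2\le\Gamma_{m-1}\Gamma_{m+1}$. Lemma~\ref{le:decay} gives $\Gamma_m\le Ce^{-2mT}$, with $C$ independent of $m$. A log-convex sequence obeying this bound satisfies $\Gamma_1\le e^{-2T}\Gamma_0$.

Let $h'$ be the fold of $h$ in $\mathcal P'$ that keeps $y$. The other fold is $h^{(1)}$, so
\[
\Gamma(h)^2\le\Gamma_1\Gamma(h')\le e^{-2T}\,\Gamma_0\,\Gamma(h').
\]
By Remark~\ref{rk:conv}, $\Gamma_0/Z_k$ and $\Gamma(h')/Z_k$ converge to values of $S_1$. Hence $\Gamma(h)/Z_k\to0$.
\end{proof}

\section{Vanishing of the charge}\label{sec:proof}

From now on the limit is regular and $S_1\not\equiv0$. By Proposition~\ref{prop:large}, we may assume that $g_k^2\le M:=g_*^2$.

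\subsection{The running charge and the effective action}

By Lemma~\ref{le:dom} and Minlos' theorem, $S_0$ is the characteristic functional of a random $2$-form $F$. It is closed, Euclidean invariant, reflection positive and mixing, and
\begin{equation}\label{eq:subG}
\E\big[e^{F(\sigma)}\big]\le\exp(M\|\Pi\sigma\|^2/2).
\end{equation}
In particular $|\E\prod_{j\le n}F(\sigma_j)|\le(Cn)^{n/2}\prod_j\|\sigma_j\|$, which implies the growth condition of the Osterwalder--Schrader theorem \cite{OS}. By that theorem, the moments of $F$ at distinct points are the Schwinger functions of a Wightman tensor field.

The covariance $Q$ of $F$ is a Fourier multiplier. By invariance, it is scalar on the range of $\Pi$. The K\"all\'en--Lehmann representation then reads
\begin{equation}\label{eq:KL}
Q(\sigma)=\int w(p)\,|\widehat{\Pi\sigma}(p)|^2\frac{\dd p}{(2\pi)^4},\qquad w(p)=\int_{[0,\infty)}\frac{p^2}{p^2+s}\,\varrho(\dd s),
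\end{equation}
for a positive measure $\varrho$. The function $w$ is the square of the running charge. As $|p|\to\infty$, it increases to the total mass $w_\infty\le M$ of $\varrho$. Our goal is to show that $w_\infty=0$.

After a translation, we can fix $y\ne0$ such that $S_1(0,y;\cdot)\not\equiv0$. Set
\[
\Psi_0(\sigma)=\log S_0(\sigma)+\tfrac12Q(\sigma),\qquad\Psi_1(\sigma)=\log S_1(0,y;\sigma)+\tfrac12Q(\sigma).
\]

\begin{lemma}\label{le:convex}
The functions $\Psi_0$ and $\Psi_1$ are finite and convex on $L^2$, and $0\le\Psi_0\le Q/2$.
\end{lemma}

\begin{proof}
Inequality \eqref{eq:par} passes to the limit. It gives $S_0(2\sigma)\ge S_0(\sigma)^4$, so that
\[
1\ge S_0(\sigma)\ge\lim_{j\to\infty}S_0(2^{-j}\sigma)^{4^j}=e^{-Q(\sigma)/2}.
\]
It then shows that $S_1(0,y;\cdot)$, being positive somewhere, is positive everywhere. Taking logarithms, we get
\[
\Psi_n(\sigma+\tau)+\Psi_n(\sigma-\tau)\ge2\Psi_n(\sigma)+2\Psi_0(\tau)\ge2\Psi_n(\sigma),\qquad n=0,1.
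\]
We conclude by continuity.
\end{proof}

Let $h=h_{0,y}$ be the continuum Coulomb field. By (E), Lemma~\ref{le:fold} and Remark~\ref{rk:conv} apply to any hyperplane. Suppose that $0$ and $y$ both lie strictly on its $-$ side. Then $h_+$ is co-closed, so $h_+=\delta\tau$ with $\tau=\dd\Delta^{-1}h_+$, and $h_-=h+h^\theta-\delta\tau$. For $\sigma$ supported on the $+$ side, we obtain
\begin{equation}\label{eq:fold}
S_1(0,y;\sigma)^2\le S_2\big((0,\theta y),(y,\theta0);-\tau\big)\;S_0(\tau+\sigma+\sigma^\theta).
\end{equation}

\subsection{Sources covering many scales}

Set $r_0=|y|/2$. For $r<r_0$, let $N=\log(r_0/r)$, and let $\chi_r(z)$ be $\log(r_0/|z|)$ truncated to the interval $[0,N]$. For $\eta\in\mathcal C^\infty(\mathbb S^3)$, define
\[
a_\eta=\eta(z/|z|)\,\dd\chi_r.
\]
Then $\dd a_\eta=\dd\eta\wedge\dd\chi_r$, and $\|\dd a_\eta\|^2=N\int_{\mathbb S^3}|\nabla\eta|^2$. All the asymptotics below are as $r\to0$.

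The following estimate is proved in Section~\ref{sec:tech}.

\begin{prop}\label{prop:tech}
For every $\eta\in\mathcal C^\infty(\mathbb S^3)$, we have $\Psi_0(\dd a_\eta)=o(N)$.
\end{prop}

On the span of the forms $a_\eta$, consider the convex function
\[
\Xi(a)=\Psi_1(\dd a)+w_\infty\la h,a\ra.
\]
Since $\la h,\dd\chi_r\ra=\chi_r(0)-\chi_r(y)=N$, we have the Ward identity
\begin{equation}\label{eq:ward}
\Xi(\lambda\,\dd\chi_r)=\Psi_1(0)+\lambda w_\infty N.
\end{equation}
We now bound $\Xi$ from above on pieces of $\dd\chi_r$. The point of the next lemma is that its bound does not depend on the size of $\eta$.

\begin{lemma}\label{le:half}
There is a constant $C_1$ with the following property. Let $n$ be a unit vector with $n\cdot y<0$, and let $\eta$ be supported in $\{\omega:\omega\cdot n\ge c\}$ for some $c>0$. Then $\Xi(a_\eta)\le C_1N+o(N)$.
\end{lemma}

\begin{proof}
Write $a=a_\eta$. We apply \eqref{eq:fold} to $\sigma=\dd a$ and to the hyperplane $\{z\cdot n=cr/2\}$.

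On the $+$ side, $|z|\ge cr/2$, and the distance to $y$ is bounded below. Hence, by Hardy's inequality,
\[
\|\tau\|^2\le\int|z|^2|h_+(z)|^2\,\dd z\le CN+O(1),
\]
with $C$ an absolute constant. For small $r$, the smallest distance between the four charges is $cr$. By (T), the first factor in \eqref{eq:fold} is therefore at most $\exp(C'N+O(1))$, where $C'$ does not depend on $n$, $c$ or $\eta$.

For the second factor, set $b=a+a^\theta$. By Lemma~\ref{le:convex}, reflection invariance and Proposition~\ref{prop:tech},
\[
\Psi_0(\tau+\dd b)\le\tfrac12\Psi_0(2\tau)+\tfrac12\Psi_0(2\dd b)\le Q(\tau)+\tfrac12\Psi_0(4\dd a)=Q(\tau)+o(N).
\]
It follows that
\begin{equation}\label{eq:second}
\log S_0(\tau+\dd b)\le\tfrac12Q(\tau)-Q(\tau,\dd b)-\tfrac12Q(\dd b)+o(N).
\end{equation}

The forms $\dd a$ and $\dd b$ are bounded in $L^1$, so their Fourier transforms are bounded uniformly in $r$. Their squared $L^2$ norms are $O(N)$. Hence $\int(w_\infty-w)|\widehat{\dd b}|^2=o(N)$, and likewise for $\dd a$. Using the Cauchy--Schwarz inequality and the disjoint supports of $a$ and $a^\theta$, we get, up to errors $o(N)$,
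\[
Q(\dd b)=2Q(\dd a),\qquad Q(\tau,\dd b)=w_\infty\la\tau,\dd b\ra=w_\infty\la h_+,b\ra=2w_\infty\la h,a\ra.
\]
Inserting these in \eqref{eq:second}, and then in \eqref{eq:fold}, gives
\[
2\log S_1(0,y;\dd a)\le(C'+CM/2)N-2w_\infty\la h,a\ra-Q(\dd a)+o(N).
\]
This is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The previous lemma reaches every direction except $\hat y=y/|y|$. We remove this one using the fact that points have zero capacity in $\mathbb S^3$. For small $\alpha>0$, let $\eta_0:\mathbb S^3\to[0,1]$ be smooth, equal to $1$ near $\hat y$, and supported within distance $\alpha$ of $\hat y$, with $\int|\nabla\eta_0|^2\le C\alpha$. Then
\[
\|\dd a_{\eta_0}\|^2\le C\alpha N,\qquad|\la h,a_{\eta_0}\ra|\le C\alpha^3N+O(1).
\]
By (T), for $\lambda\ge1$,
\[
\Xi(2\lambda a_{\eta_0})\le C_2\lambda^2\alpha N+O(1),
\]
with $C_2$ independent of $\lambda$ and $\alpha$.

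For $\omega\neq\hat y$, the vector $n=\omega-\hat y$ satisfies $n\cdot\omega>0>n\cdot y$. We can thus write $1-\eta_0=\eta_1+\dots+\eta_m$, where each $\eta_j$ is as in Lemma~\ref{le:half}. Now
\[
\lambda\,\dd\chi_r=\frac12\,(2\lambda a_{\eta_0})+\sum_{j=1}^m\frac1{2m}\,(2m\lambda a_{\eta_j})
\]
is a convex combination. Apply $\Xi$, use \eqref{eq:ward}, divide by $N$, and let $r\to0$. We obtain
\[
2\lambda w_\infty\le C_2\lambda^2\alpha+C_1.
\]
Letting $\alpha\to0$ and then $\lambda\to\infty$ gives $w_\infty=0$. So $Q=0$ and $S_0\equiv1$.

For the last assertion, let $\sigma$ be supported in a half-space away from both charges. By \eqref{eq:fold}, the convex function $\lambda\mapsto\Psi_1(\lambda\sigma)$ is bounded above on $\R$, hence constant. By convexity, $\Psi_1\le\Psi_1(0)$ on the span of such $\sigma$. This span is dense, since these half-spaces cover the complement of a segment. A convex function on $L^2$ with a maximum is constant. Pairs of points at which $S_1$ vanishes for every $\sigma$ need no argument.
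\end{proof}

\section{Proof of the technical estimate}\label{sec:tech}

We proceed in three steps. We realise the magnetic field as a local quantum field, show that it obeys the free equations at short distances in all states of bounded energy, and deduce a sharp bound for a source at one scale. Convexity then gives Proposition~\ref{prop:tech}.

For a $2$-form $\sigma$, let $\sigma^{(r)}(z)=r^{-2}\sigma(z/r)$. The rescaled field $\sigma\mapsto F(\sigma^{(r)})$ has the same properties as $F$, with the same $M$. In this section, all operators refer to this rescaled field, although we omit $r$ from the notation. Constants do not depend on $r$.

\subsection{The magnetic field as an operator}

Fix a unit vector $n$ as the time direction, and write $z=(t,\mathbf z)$. A $2$-form $\sigma$ is \emph{magnetic} if $\iota_n\sigma=0$. We then view it as a family of vector fields $\sigma_t$ on $\R^3$. For $u\in\mathcal S(\R^3;\R^3)$ and $m$ times $t_j$ spaced by $2s$, integration in the time frequency gives
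\begin{equation}\label{eq:chain}
\Big\|\Pi\sum_j\pm\,\delta_{t_j}\otimes u\Big\|^2\le Cm\int|\mathbf p|\coth(s|\mathbf p|)\,|\hat u(\mathbf p)|^2\dd\mathbf p\le Cm(1+s^{-1})\|u\|_{H^{1/2}}^2.
\end{equation}
By \eqref{eq:subG}, the sharp-time field $B_t(u)=F(\delta_t\otimes u)$ is therefore well defined, and it is continuous in $t$ in every $L^p$.

Let $\mathcal H$ be the Osterwalder--Schrader space generated by the $B_t(u)$, $t\ge0$. It is the subspace of the Wightman space generated by the magnetic components. It carries a vacuum $\Omega$ and energy-momentum operators with $H\ge|\mathbf P|$. We write $E_\Lambda=\mathbf 1(H\le\Lambda)$. The variable $B_0(u)$ acts by multiplication, and the Wightman field is
\[
B(f)=\int e^{itH}B_0(f_t)e^{-itH}\dd t.
\]

\begin{lemma}\label{le:energy}
For all $s>0$, we have $\|B_0(u)e^{-sH}\|\le C(1+s^{-1/2})\|u\|_{H^{1/2}}$.
\end{lemma}

\begin{proof}
By homogeneity, assume $(1+s^{-1})\|u\|^2_{H^{1/2}}=1$. Let $V=e^{-sH}\min(B_0(u)^2,K)\,e^{-sH}$, and let $\xi\in\mathcal H$ come from a bounded function of the positive-time field. Since $x^2\le e^x+e^{-x}$, the bounds \eqref{eq:subG} and \eqref{eq:chain} give $\la\xi,V^m\xi\ra\le C_\xi C^m$. Such vectors are dense and $V\ge0$, so $\|V\|\le C$. Let $K\to\infty$.
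\end{proof}

Integrating in $s$ shows that $B(f)(1+H)^{-1}$ is bounded. Since $[H,B(f)]$ is again a smeared field, $\|B(f)B(f')E_\Lambda\|$ is bounded by Schwartz seminorms of $f$ and $f'$. This bound is unchanged when $f$ and $f'$ are translated.

We use the following theorem of Driessler and Fr\"ohlich \cite{DF}; see also \cite[Section 19.4]{GJ}. If a Wightman field has $B(f)(1+H)^{-1}$ bounded for all $f$, then $B(f)$ is essentially self-adjoint for real $f$, and the closures commute strongly when the supports are spacelike separated. The bounded functions of the $B(f)$ thus generate a local net in the sense of Appendix~\ref{app}. The clustering required there comes from (C).

\subsection{The free equations at short distances}

Let $\Box$ be the wave operator. The next lemma is an asymptotic form of the Jost--Schroer argument.

\begin{lemma}\label{le:free}
For Schwartz functions $f,f'$ and any $\Lambda$, as $r\to0$,
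\[
\|B(\Box f)E_\Lambda\|\to0,\qquad\big\|E_\Lambda\big(D-\la\Omega,D\Omega\ra\big)E_\Lambda\big\|\to0,\quad\text{where }D=i[B(f),B(f')].
\]
\end{lemma}

\begin{proof}
By the energy bounds, we may take $f$ and $f'$ real and compactly supported.

\emph{The wave equation.} Let $G=B(\Box f)$. Rescaling sends the squared mass $s$ in \eqref{eq:KL} to $r^2s$. Hence
\[
\|G\Omega\|^2=\int(r^2s)^2\,\Phi(r^2s)\,\varrho(\dd s)
\]
for a rapidly decreasing function $\Phi$. Since $\varrho$ is finite, this tends to $0$. Apply Proposition~\ref{prop:RS} to $G\,\mathbf 1(|G|\le K)$. The remainder has norm at most $\|G^2E_\Lambda\|/K\le C/K$ on the range of $E_\Lambda$. The first claim follows.

\emph{Translation invariance of the commutator.} By polarisation, it suffices to consider expectations in unit vectors $\psi=E_\Lambda\psi$, which may depend on $r$. Along a subsequence, $\la\psi,i[B(x),B(x')]\psi\ra$ converges to a tempered distribution $W(x,x')$. It vanishes when $x-x'$ is spacelike. By the first claim, it solves the wave equation in each variable.

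Let $\tilde W(q,\zeta)$ be its Fourier transform in $(x+x')/2$, with $\zeta=x-x'$. The difference and the sum of the two equations give, with Minkowski squares,
\[
q\cdot\partial_\zeta\tilde W=0,\qquad(\Box_\zeta-q^2/4)\tilde W=0.
\]
By the first equation, the support is a union of lines $\zeta+\R q$, which contain no spacelike vector. For $q\ne0$, the reverse Cauchy--Schwarz inequality then forces $\zeta\in\R q$. Near any point of this submanifold, it is contained in a hypersurface whose conormal has a non-null $\zeta$-component. Such a hypersurface is non-characteristic for the second equation. By Holmgren's theorem \cite[Theorem 8.6.5]{Hor}, a solution supported on one side of a non-characteristic hypersurface vanishes near it. So $\tilde W$ is supported at $q=0$.

It follows that $W(f,f')$ is a polynomial function of a joint translation of $f$ and $f'$. This function is bounded, hence constant.

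\emph{Identification of the constant.} The closure of $D$ is affiliated with a local algebra. Truncating it at $|D|\le K$ changes its expectation in any unit vector in the range of $E_\Lambda$ by at most $C/K$. By Proposition~\ref{prop:Dir}, an average over translates of $D$ at distance at most $L+1$ satisfies
\[
\big|\la\psi,D(\varphi_L)\psi\ra-\la\Omega,D\Omega\ra\big|\le C(KL^{-1/2}+K^{-1}).
\]
By the previous step, $\la\psi,D(\varphi_L)\psi\ra$ and $\la\psi,D\psi\ra$ have the same limit. Let $L\to\infty$, then $K\to\infty$.
\end{proof}

\subsection{A source at a single scale}

Let $\sigma$ be a smooth magnetic form supported in a compact time interval inside $(0,T)$, and Schwartz in space. The insertion of $e^{iF(\sigma^{(r)})}$ in the slab $0<t<rT$ acts on $\mathcal H$ by the Dyson series
\begin{equation}\label{eq:dyson}
X(\sigma)=\sum_{m\ge0}i^m\!\!\int\limits_{0<t_1<\dots<t_m<T}\!\!e^{-t_1H}B_0(\sigma_{t_1})e^{-(t_2-t_1)H}\cdots B_0(\sigma_{t_m})e^{-(T-t_m)H}\,\dd t.
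\end{equation}
By Lemma~\ref{le:energy}, the integrands have integrable bounds, and the $m$-th term has norm at most $(C\sup_t\|\sigma_t\|_{H^{1/2}})^m/\sqrt{m!}$. All of this is uniform in $r$. For sources in successive slabs, $S_0$ is the vacuum expectation of the product of the corresponding operators.

\begin{lemma}\label{le:single}
Let $\beta$ be a smooth magnetic form with compact support in $\{0<t<T\}$. Then
\[
\limsup_{r\to0}\|X(\Delta\beta)\|\le\exp\big(-w_\infty\|\dd\delta\beta\|^2/2\big).
\]
\end{lemma}

\begin{proof}
Let $\sigma=\Delta\beta$, so that $\Pi\sigma=\dd\delta\beta$. By the uniform bounds on \eqref{eq:dyson}, we may replace $\beta$ by an approximation whose spatial Fourier transform is supported in $\{|\mathbf p|\le R\}$. Choose $\kappa\in\mathcal S(\R)$ such that $\hat\kappa$ has compact support and equals $1$ on $[-R-1,R+1]$.

Call a family of operators \emph{negligible} if it tends to zero in norm between any two projections $E_\Lambda$. Between such projections, $B_0(\sigma_t)$ coincides with $B(\kappa'\otimes\sigma_t)$, provided $\hat\kappa'=1$ on a large enough interval. The Fourier transform of $(\kappa'-\kappa)\otimes\sigma_t$ vanishes near the light cone, so this function lies in the range of $\Box$. By Lemma~\ref{le:free}, the difference $B_0(\sigma_t)-B(\kappa\otimes\sigma_t)$ is negligible.

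In \eqref{eq:dyson}, each field is flanked by semigroups, which suppress high energies uniformly. By dominated convergence, we may thus replace each $B_0(\sigma_t)$ with $B(\kappa\otimes\sigma_t)$, at the cost of $o(1)$ in norm. The integrand becomes $b(t_1)\cdots b(t_m)e^{-TH}$, where
\[
b(t)=e^{-tH}B(\kappa\otimes\sigma_t)e^{tH}=B(f^t),\qquad\hat f^t(p_0,\mathbf p)=e^{-tp_0}\hat\kappa(p_0)\hat\sigma_t(\mathbf p),
\]
and $p_0$ is the energy transfer. The $b(t)$ change the energy by a bounded amount and are uniformly bounded on the range of each $E_\Lambda$. So multiplying a negligible family by one of them gives a negligible family.

By Lemma~\ref{le:free}, each commutator $[b(t),b(t')]$ is a scalar up to a negligible term. Moreover, two integrations by parts give
\[
\int\hat f^t\,\dd t=(|\mathbf p|^2-p_0^2)\,\hat\kappa(p_0)\int e^{-tp_0}\hat\beta_t(\mathbf p)\,\dd t,
\]
so that $\int b(t)\dd t$ is negligible. When commutators are central, we have the identity of formal power series
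\[
\sum_m(i\lambda)^m\int_{t_1<\dots<t_m}b(t_1)\cdots b(t_m)\,\dd t=\exp\Big(i\lambda\int b\Big)\exp\Big(-\frac{\lambda^2}2\int_{t<t'}[b(t),b(t')]\Big).
\]
We apply it term by term. The last factor $e^{-(T-t_m)H}$ in \eqref{eq:dyson} suppresses high energies uniformly, so negligible errors tend to zero in norm. We obtain
\[
\big\|X(\sigma)-e^{-\gamma_r/2}e^{-TH}\big\|\to0
\]
for a bounded family of scalars $\gamma_r$. The vacuum expectation of the term $m=2$ shows that $\gamma_r=Q(\sigma^{(r)})+o(1)$. By \eqref{eq:KL}, this tends to $w_\infty\|\Pi\sigma\|^2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:tech}}

On the annulus $\{r<|z|<r_0\}$, the form $\dd a_\eta$ equals $\varsigma=-\dd\eta\wedge\dd\log|z|$, and it vanishes elsewhere. The coefficients of $\varsigma$ are homogeneous of degree $-2$. On $\mathbb S^3$ they are derivatives of $\eta$ along infinitesimal rotations, so they have mean zero. Solving a Poisson equation on the sphere, we find a smooth $2$-form $\beta$ on $\R^4\setminus\{0\}$, with coefficients homogeneous of degree $0$, such that $\Delta\beta=\varsigma$.

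If $n_1,n_2,n_3$ are linearly independent, then every $2$-form is a sum of three forms that are magnetic for these respective directions. Indeed, the subspaces $n_j\wedge\R^4$ of $\bigwedge^2\R^4$ have trivial common intersection. Using a dyadic partition of unity, refined into small balls, we can therefore write
\[
\beta(z)=\sum_{l=1}^{L}\sum_{k\in\Z}\beta_l(2^kz).
\]
Here $L$ is finite, and each $\beta_l$ is smooth, magnetic for some direction $n_l$, and compactly supported in a slab $\{t_l<z\cdot n_l<2t_l\}$ with $t_l>0$.

Let $I$ be the set of $k$ such that $r\le2^{-k}\le r_0$, so that $|I|=N/\log2+O(1)$. Set
\[
\sigma_l=\sum_{k\in I}(\Delta\beta_l)^{(2^{-k})},\qquad\sigma_0=\dd a_\eta-\sum_{l=1}^L\sigma_l.
\]
The form $\sigma_0$ comes only from the two ends of the range of scales, so $\|\sigma_0\|=O(1)$. With $\lambda=L+1$, Lemma~\ref{le:convex} gives
\[
0\le\Psi_0(\dd a_\eta)\le\frac1\lambda\sum_{l=1}^L\Psi_0(\lambda\sigma_l)+O(1).
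\]

Fix $l\ge1$. The terms of $\sigma_l$ lie in successive slabs orthogonal to $n_l$. Bounding the product of their operators by the product of the norms, and using Lemma~\ref{le:single}, we get
\[
\log S_0(\lambda\sigma_l)\le-\tfrac12\lambda^2w_\infty|I|\,\|\dd\delta\beta_l\|^2+o(N).
\]
On the other hand, the dilates of $\Pi\Delta\beta_l=\dd\delta\beta_l$ have disjoint supports. Hence
\[
Q(\lambda\sigma_l)\le\lambda^2w_\infty\|\Pi\sigma_l\|^2=\lambda^2w_\infty|I|\,\|\dd\delta\beta_l\|^2.
\]
It follows that $\Psi_0(\lambda\sigma_l)\le o(N)$, which concludes the proof.\qed

\appendix

\section{Local operators in states of bounded energy}\label{app}

A \emph{local net} on four-dimensional Minkowski space consists of the following data.
\begin{itemize}
\item A continuous unitary representation $U$ of the translations, with $H\ge|\mathbf P|$.
\item An invariant unit vector $\Omega$, such that $U(0,\mathbf x)\to|\Omega\ra\la\Omega|$ weakly as $|\mathbf x|\to\infty$.
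\item An increasing, translation-covariant family of von Neumann algebras $\mathfrak A(O)$, indexed by bounded open sets. They commute at spacelike separation, and $\Omega$ is cyclic for their union.
\end{itemize}
We write $Y(x)=U(x)YU(-x)$ and $Y(\varphi)=\int\varphi(x)Y(x)\dd x$. Fix a smooth probability density $\varphi$ supported in the unit ball of $\R^4$. Let $\varphi_L$ be its average under spatial translations of length at most $L$.

\begin{prop}\label{prop:Dir}
For every bounded $O$ there is a constant $C$, independent of the net, such that for all $Y\in\mathfrak A(O)$ and all unit vectors $\psi=E_\Lambda\psi$,
\[
\big|\la\psi,Y(\varphi_L)\psi\ra-\la\Omega,Y\Omega\ra\big|\le C\|Y\|(\Lambda/L)^{1/2}.
\]
\end{prop}

\begin{proof}
We may assume that $Y$ is self-adjoint, with $\|Y\|\le1$. For real $\xi\in\mathcal C_c^\infty(\R^3)$, let $Z=\int\xi(\mathbf x)Y(\varphi)(0,\mathbf x)\dd\mathbf x$. Let $K=H\pm P_j$, which is non-negative. Commutation with $K$ replaces $\varphi$ by one of its derivatives. By locality,
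\[
\big\|[Z,[Z,K]]\big\|\le C\iint_{|\mathbf x-\mathbf x'|\le C}|\xi(\mathbf x)\xi(\mathbf x')|\,\dd\mathbf x\,\dd\mathbf x'\le C\|\xi\|^2.
\]
By Taylor's formula, for all real $\lambda$,
\[
0\le\la e^{i\lambda Z}\psi,Ke^{i\lambda Z}\psi\ra\le2\Lambda+\lambda\la\psi,i[K,Z]\psi\ra+C\lambda^2\|\xi\|^2.
\]
Hence $|\la\psi,[K,Z]\psi\ra|\le C\Lambda^{1/2}\|\xi\|$. Taking the difference of the two signs gives the same bound for $[P_j,Z]$.

This says that the function $u(\mathbf x)=\la\psi,Y(\varphi)(0,\mathbf x)\psi\ra-\la\Omega,Y\Omega\ra$ satisfies $\|\nabla u\|\le C\Lambda^{1/2}$. By locality, cyclicity and clustering, $u$ tends to $0$ at infinity. The Sobolev inequality in $\R^3$ gives $\|u\|_{L^6}\le C\Lambda^{1/2}$. We conclude by H\"older's inequality on the ball of radius $L$.
\end{proof}

\begin{prop}\label{prop:RS}
Consider a sequence of local nets, and uniformly bounded operators $Y_j\in\mathfrak A_j(O)$ for a fixed bounded $O$. If $\|Y_j\Omega_j\|\to0$, then $\|Y_jE_\Lambda\|\to0$ for every $\Lambda$.
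\end{prop}

\begin{proof}
We omit the index $j$, and assume $\|Y\|\le1$. Let $\psi=E_\Lambda\psi$ and $\xi$ be unit vectors. Set
\[
V=\int_{|x|<1}Y(x)^*Y(x)\,\dd x,\qquad\epsilon=\la\Omega,V\Omega\ra^{1/2},\qquad P=\mathbf 1(V\le\epsilon).
\]
Then $\epsilon\to0$, the projection $P$ is localised in a fixed bounded set, and $\la\Omega,(1-P)\Omega\ra\le\epsilon$. Fix $L$. By Proposition~\ref{prop:Dir}, there is a point $x_0$ with $|x_0|\le L+1$ such that $\psi'=P(x_0)\psi$ satisfies
\[
\|\psi-\psi'\|^2\le\epsilon+C(\Lambda/L)^{1/2}.
\]
By the choice of $P$, we also have $\int_{|x-x_0|<1}\|Y(x)\psi'\|^2\dd x\le\epsilon$.

Let $G(x)=\la\xi,YU(-x)\psi'\ra$. Then $|G(x)|\le\|Y(x)\psi'\|\le1$, and the Fourier transform of $G$ is supported in one half of the closed light cone. Any weak-$*$ limit point of $G$ in $L^\infty$ has the same spectral property, and vanishes on an open set. By the edge-of-the-wedge theorem \cite[Section 2-5]{SW}, such a function is zero. So $G\to0$ weakly-$*$.

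Choose $f\in\mathcal S(\R^4)$, depending only on $\Lambda$, such that $T=\int f(x)U(-x)\dd x$ is a contraction and acts as the identity on the range of $E_\Lambda$. Then
\[
\la\xi,Y\psi\ra=\int fG+\la\xi,YT(\psi-\psi')\ra.
\]
Hence $\limsup\|YE_\Lambda\|\le C(\Lambda/L)^{1/4}$. Let $L\to\infty$.
\end{proof}

\end{document}
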